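# Infinite homology in degree 2g−4 for subgroups of the Torelli group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akita proved that the total rational homology of the Torelli group, and that of the Johnson kernel, are infinite dimensional in large genus. Later work located infinite homology in degrees at least $2g-3$. We go below this degree: every infinite-index subgroup of the Torelli group that contains a term of its lower central series has infinite-dimensional rational homology in degree $2g-4$. In particular, the genus 3 Johnson kernel is not finitely presented. We also show that Torelli groups with any number of marked points and disks have infinite-dimensional homology in every degree from $2g-3$ to the top.

## 1. Introduction

We use the notation of Akita [A1]. Thus $\mathcal M_{g,r}^n$ is the mapping class group of the closed surface $\Sigma_g$ relative to $n$ points and $r$ disks. The Torelli group $\mathcal I_{g,r}^n$ is the kernel of its action on $H=H_1(\Sigma_g;\mathbb Z)$. For $n+r\le1$, the Johnson kernel $\mathcal K_{g,r}^n$ is the subgroup generated by separating twists. Zero indices are omitted. The lower central series of a group $G$ is $G=\gamma_1G\supset\gamma_2G\supset\cdots$. Homology has rational coefficients unless stated otherwise.

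### Known results

Akita [A1] proved that $H_*(\mathcal I_g^n)$ is infinite dimensional when $g$ is large compared with $n$. He extended this to all decorations for $g\ge7$ in [A2]. He also proved that $H_*(\mathcal K_g)$ and $H_*(\mathcal K_g^1)$ are infinite dimensional for $g\ge3$. His argument does not identify a degree. The best results on individual degrees are the following.

* **Torelli group, infinite range.** After results of Mess, Johnson–Millson (see [Me]) and Hain [H] in genus 2 and 3, Bestvina–Bux–Margalit [BBM] proved that $\operatorname{cd}\mathcal I_g=3g-5$ and $\dim H_{3g-5}(\mathcal I_g)=\infty$. Gaifullin [G1] proved that $\dim H_k(\mathcal I_g)=\infty$ for $2g-3\le k\le3g-6$.
* **Torelli group, finite range.** Gaifullin proved that $H_k(\mathcal I_g;\mathbb Z)$ is finitely generated for $k\le g-2$ [G4], and for $(g,k)=(3,2)$ [G5].
* **Johnson kernel.** One has $\operatorname{cd}\mathcal K_g=2g-3$ [BBM] and $\dim H_{2g-3}(\mathcal K_g)=\infty$ [G2]. The group $\mathcal K_g$ is finitely generated for $g\ge4$ [EH, CEP], and $H_1(\mathcal K_3;\mathbb Z)$ is finitely generated [G3].

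To my knowledge, none of these groups was known to have infinite-dimensional homology in a degree below $2g-3$.

### New results

**Theorem A.** *Let $g\ge3$ and $n,r\ge0$. Let $N\le\mathcal I_{g,r}^n$ be a subgroup that contains some $\gamma_c\mathcal I_{g,r}^n$ and whose image in $\mathcal I_g$ has infinite index. Then*
$$\dim H_{2g-4}(N;\mathbb Q)=\infty .$$

The theorem applies to $\mathcal K_g$, $\mathcal K_g^1$ and $\mathcal K_{g,1}$. It also applies to all proper terms of the Johnson filtration and of the lower central series of $\mathcal I_g$, and to the kernel of every nonzero homomorphism $\mathcal I_g\to\mathbb Z$. None of these groups has a classifying space with finite $(2g-4)$-skeleton.

**Corollary B.** *The group $\mathcal K_3$ is not finitely presented. The space $H_k(\mathcal K_3)$ is infinite dimensional exactly when $k=2$ or $k=3$.*

Let $\tau:\mathcal I_g\to\Lambda=\wedge^3H/H$ be the Johnson homomorphism.

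**Theorem C.** *Let $g\ge3$.*

1. *$H_{2g-4}(\mathcal K_g;\mathbb Z)$ contains a nonzero free $\mathbb Z[\Lambda]$-module.*
2. *There is a constant $C_g$ such that the finite-index subgroups $N_\ell=\tau^{-1}(\ell\Lambda)$ of the Torelli group satisfy*
$$\dim H_{2g-4}(N_\ell)\ \ge\ (1-C_g/\ell)\,[\mathcal I_g:N_\ell].$$

The next theorem sharpens Akita's theorem on decorated Torelli groups, by removing the restriction on the genus and identifying the degrees. It is deduced from the classes constructed in [BBM, G1], where the top degree for $n+r=1$ already appears.

**Theorem D.** *Let $g\ge2$ and $n+r\ge1$. Then $H_k(\mathcal I_{g,r}^n)$ is infinite dimensional for*
$$2g-3\le k\le 3g-4+n+2r,$$
*and vanishes for larger $k$. For $g=2,3$ it is finite dimensional for all smaller $k$.*

In genus 3, Theorem A is sharp in two ways. The degree cannot be lowered, by [G3], and the infinite-index hypothesis cannot be dropped, by [G5]. I do not decide whether $H_k(\mathcal I_g)$ itself is finite dimensional for $g\ge4$ and $g-1\le k\le2g-4$.

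**Method.** The hyperelliptic locus has real codimension $2g-4$, and it has infinitely many components in the quotient of Teichmüller space by $\mathcal K_g$. We construct a compact cycle with nonzero intersection number with one of them. The cycle lies near a stratum of nodal curves. That stratum has a semismall map to an algebraic torus, with the hyperelliptic curves as a half-dimensional fibre. Generic vanishing for perverse sheaves then gives a twisted cycle, which we lift to every nilpotent cover.

In Sections 2–5 we assume $g\ge3$ and put
$$h=g-1,\qquad d=2h-2=2g-4 .$$

## 2. Intersecting with the hyperelliptic locus

We use the following results of Johnson [J].

* **(J1)** The group $\Lambda$ is free abelian, and $\tau$ is surjective and $\mathcal M_g$-equivariant with kernel $\mathcal K_g$. Elements of $\mathcal K_g$ act on $\pi_1\Sigma_g/\gamma_3\pi_1\Sigma_g$ by inner automorphisms.
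* **(J2)** The group $\mathcal I_g$ is finitely generated, and $\tau$ induces an isomorphism $H_1(\mathcal I_g)\cong\Lambda\otimes\mathbb Q$.
* **(J3)** The group $H_1(\mathcal I_{g,1};\mathbb Z)$ has an $\mathcal M_{g,1}$-invariant filtration with quotients $\wedge^3H$, $\wedge^2(H/2H)$, $H/2H$ and $\mathbb Z/2$.

Let $D\subset\mathcal M_g$ be the conjugacy class of hyperelliptic involutions. For $j\in D$, let $\mathcal H_j$ be its fixed set in Teichmüller space $\mathcal T_g$. These sets form a locally finite family of disjoint closed complex submanifolds of real codimension $d$.

Fix $\iota\in D$. Every element of $D$ acts by $-1$ on $H$, so we may define
$$e:D\to\tfrac12\Lambda,\qquad e(j)=\tfrac12\tau(j\iota).$$
For $\varphi\in\mathcal M_g$ we have $\varphi j\varphi^{-1}\iota=\varphi(j\iota)\varphi^{-1}\cdot\varphi\iota\varphi^{-1}\iota$. Hence
$$e(\varphi j\varphi^{-1})=\varphi\cdot e(j),\qquad\text{where}\quad \varphi\cdot v:=\varphi_*v+e(\varphi\iota\varphi^{-1}).$$
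This defines an affine action of $\mathcal M_g$ on $\frac12\Lambda$. Since $\iota$ acts by $-1$ on $\Lambda$, an element $\varphi\in\mathcal I_g$ acts as translation by $\tau(\varphi)$.

Let $N\le\mathcal I_g$. The manifold $\mathcal T_g/N$ is a classifying space for $N$. For each coset $\xi\in\frac12\Lambda/\tau(N)$, the union of the $\mathcal H_j$ with $e(j)\in\xi$ is $N$-invariant. It descends to a properly embedded complex submanifold $\mathcal H_\xi\subset\mathcal T_g/N$. Intersection numbers define a map
$$J_N:H_d(N)\to\mathbb Q[\tfrac12\Lambda/\tau(N)],\qquad J_N(z)=\sum_\xi(z\cdot\mathcal H_\xi)\,[\xi].$$
The sum is finite because cycles are compact. The maps $J_N$ are compatible with inclusions of subgroups.

Write $J=J_{\mathcal K_g}$, which takes values in $\mathbb Q[\frac12\Lambda]$. Since $\mathcal M_g$ acts holomorphically on $\mathcal T_g$,
$$J(\varphi_*z)=\varphi\cdot J(z)\qquad(\varphi\in\mathcal M_g). \tag{1}$$

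The next two sections prove the following.

**Proposition 1.** *For every $c\ge2$, the image of $H_d(\gamma_c\mathcal I_{g,1})\to H_d(\mathcal K_g)$ contains a class $z$ with $J(z)\ne0$.*

## 3. Cycles in nilpotent covers of a configuration space

We need a case of the vanishing theorem of Dwyer [Dw] and Robinson [R]. We include a proof.

**Lemma 2.** *Let $Q$ be a finitely generated nilpotent group, and let $M$ be a finitely generated $\mathbb C[Q]$-module with $H_0(Q;M)=0$. Then the trivial module $\mathbb C$ is not a subquotient of $M$, and $H_*(Q;M)=0$.*

*Proof.* The ring $\mathbb C[Q]$ is Noetherian. We induct on the length of a central series of $Q$ with cyclic factors, the case $Q=1$ being trivial. Let $\langle t\rangle$ be the last nontrivial term, and put $x=t-1$, a central element of $\mathbb C[Q]$. Each $x^iM/x^{i+1}M$ is a quotient of $M/xM$. By induction it has no trivial subquotient.

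Let $M'\subset M$ be a submodule. The ascending chain of submodules $\{m:x^im\in M'\}$ stabilizes, so $M'\cap x^kM\subset xM'$ for large $k$. A trivial quotient of $M'$ would therefore be a subquotient of $M/x^kM$, which is impossible. This proves the first assertion.

Each $H_q(\langle t\rangle;M)$ is $M/xM$, $\ker x$, or $0$, and so has no trivial quotient. By induction its homology over $Q/\langle t\rangle$ vanishes. The Hochschild–Serre spectral sequence gives $H_*(Q;M)=0$. ∎

Put $p_1=1$ and $q_1=-1$, and let
$$X=\{(p_2,q_2,\dots,p_h,q_h)\in\mathbb C^d:\ p_1,q_1,\dots,p_h,q_h\text{ are distinct}\}.$$
Let $\sigma$ be the involution of $X$ given by $(p_j,q_j)\mapsto(-q_j,-p_j)$. Its fixed set
$$Z=\{q_j=-p_j\text{ for all }j\}$$
is a connected complex submanifold of real dimension and codimension $d$. Define $f:X\to T=(\mathbb C^*)^d$ by the coordinates
$$a_j=\frac{p_j-1}{q_j+1},\qquad b_j=\frac{p_j+1}{q_j-1}\qquad(2\le j\le h).$$
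We have
$$a_j+1=\frac{p_j+q_j}{q_j+1},\qquad b_j+1=\frac{p_j+q_j}{q_j-1}.$$
So $(a_j,b_j)=(-1,-1)$ exactly when $p_j+q_j=0$. Otherwise $(a_j,b_j)$ determines $(q_j-1)/(q_j+1)$, and hence determines $(p_j,q_j)$. Two consequences follow.

* $Z=f^{-1}(o)$, where $o=(-1,\dots,-1)$.
* If exactly $s$ coordinate pairs of a point of $T$ equal $(-1,-1)$, then its fibre has complex dimension at most $s$. Such points form a set of complex dimension $d-2s$.

Choose a base point in $Z$, and put $\pi=\pi_1X$, $A=H_1(T;\mathbb Z)$ and $\chi=f_*:\pi\to A$. A loop in $X$ is a pure braid, and the coordinates of $\chi$ are differences of linking numbers:
$$\operatorname{lk}(p_j,p_1)-\operatorname{lk}(q_j,q_1),\qquad \operatorname{lk}(p_j,q_1)-\operatorname{lk}(q_j,p_1). \tag{2}$$
The involution $\sigma$ inverts each $a_j$ and $b_j$, so $\chi\circ\sigma_*=-\chi$.

Let $\widetilde Z$ be the base component of the preimage of $Z$ in the universal cover of $X$. Give the component $u\widetilde Z$, for $u\in\pi$, the *label* $\chi(u)$. This is well defined because $f$ is constant on $Z$.

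For a subgroup $\pi'\le\ker\chi$, the labels descend to the corresponding cover $X'$ of $X$. Counting intersections with the preimage of $Z$ according to their labels gives a map
$$J':H_d(X')\to\mathbb Q[A].$$

**Lemma 3.** *If $\pi'\le\ker\chi$ is normal in $\pi$ and $Q=\pi/\pi'$ is nilpotent, then $J'\neq0$.*

*Proof.* We may use complex coefficients.

*Step 1: a twisted cycle.* The complex $P=Rf_!\mathbb C_X[d]$ is perverse. Indeed, $X$ is smooth and $f$ is affine, so $P\in{}^pD^{\ge0}$ by Artin's theorem [BBD, 4.1.2]. The stalk of $\mathcal H^i(P)$ at $t$ is $H_c^{i+d}(f^{-1}(t);\mathbb C)$. With $s$ as above, this stalk vanishes unless $d-2s\le-i$. Hence $\dim\operatorname{supp}\mathcal H^i(P)\le-i$, which says that $P\in{}^pD^{\le0}$.

Restriction to $Z$, followed by the trace $H^d_c(Z;\mathbb C)\cong\mathbb C$, gives a morphism from $P$ to the skyscraper sheaf $\mathbb C_o$. It is nonzero, since it is an isomorphism on the stalk of $\mathcal H^0$ at $o$. As $\mathbb C_o$ is simple, we obtain an exact sequence of perverse sheaves
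$$0\to P'\to P\to\mathbb C_o\to0 .$$

We now apply the generic vanishing theorem of Gabber–Loeser [GL]; see [LMW] for the complex setting. It states that if $F$ is an algebraically constructible perverse sheaf on $T$, then $H^i(T;F\otimes L)=0$ for all $i\ne0$ and all rank one local systems $L$ in a nonempty Zariski open set. By Verdier duality the same holds with compact supports.

Choose $L$ generic for both $P$ and $P'$, with monodromy $\lambda:A\to\mathbb C^*$. Poincaré duality gives $H_q(X;f^*L)\cong H_c^{d-q}(T;P\otimes L)$. Thus
$$H_q(X;f^*L)=0\qquad(q\ne d). \tag{3}$$
Since $H^1_c(T;P'\otimes L)=0$, the map
$$H_d(X;f^*L)\cong H^d_c(X;f^*L)\longrightarrow H^d_c(Z;f^*L)\cong\mathbb C \tag{4}$$
is surjective. This map is intersection with $Z$.

*Step 2: lifting to $X'$.* The space $X$ has finite homotopy type, so each $M_q=H_q(X';\mathbb C)\otimes\mathbb C_\lambda$ is a finitely generated $\mathbb C[Q]$-module. Consider the spectral sequence of the covering,
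$$E^2_{p,q}=H_p(Q;M_q)\Longrightarrow H_{p+q}(X;f^*L).$$
Let $q<d$, and suppose that all rows below row $q$ vanish. Then $H_0(Q;M_q)\cong H_q(X;f^*L)$, which is zero by (3). By Lemma 2, row $q$ vanishes too.

By induction all rows below row $d$ vanish. So $H_d(X';\mathbb C)\to H_d(X;f^*L)$ is surjective. Its composite with the surjection (4) is $J'$ followed by evaluation at $\lambda$. Hence $J'\ne0$. ∎

## 4. From configurations to curves

For $y\in X$, form a stable curve of genus $g$ as follows. In $\mathbb P^1$, identify $p_j$ with $q_j$ for $1\le j\le h$. Then attach $\infty$ to the origin of an elliptic curve $E_s=\mathbb C/(\mathbb Z+s\mathbb Z)$.

Let $\zeta$ be the coordinate on $\mathbb P^1$ and $w$ the flat coordinate on $E_s$. For small $t=(t_0,\dots,t_h)$, define $C(y,s,t)$ by plumbing the nodes:
$$(\zeta-p_j)(\zeta'-q_j)=t_j,\qquad \zeta^{-1}w=t_0 .$$
Here $\zeta'$ denotes the coordinate $\zeta$ near $q_j$.

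The map $(\zeta,w)\mapsto(-\zeta,-w)$ respects these equations and induces isomorphisms
$$C(y,s,t)\cong C(\sigma y,s,t). \tag{5}$$
If $y\in Z$ and all $t_i\neq0$, this is an involution of a smooth curve. It fixes $\zeta=0$, two points on each of the $h$ nonseparating necks, and three points of $E_s$. These are $2g+2$ points in all, so the involution is hyperelliptic.

Choose a relatively compact, $\sigma$-invariant open set $X_0\subset X$ containing the base point, such that $X_0\subset X$ and $Z\cap X_0\subset Z$ are homotopy equivalences. A large sublevel set of $\sum(|a-b|^2+|a-b|^{-2})$, summed over pairs of points of the configuration, will do. Fix $s$, and take $t=(\varepsilon,\dots,\varepsilon)$ with $\varepsilon>0$ small. This gives a holomorphic family of smooth curves over $X_0$.

Mark the base fibre so that its hyperelliptic involution is $\iota$. We obtain a monodromy homomorphism $\rho:\pi\to\mathcal M_g$ and a $\rho$-equivariant holomorphic map
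$$\Phi:\widetilde X_0\to\mathcal T_g .$$
The part of $E_s$ away from the neck is constant in the family. Choosing a disk there lifts $\rho$ to $\tilde\rho:\pi\to\mathcal M_{g,1}$. By (5), for all $u\in\pi$,
$$\rho(\sigma_*u)=\iota\rho(u)\iota,\qquad \Phi(u\widetilde Z\cap\widetilde X_0)\subset\mathcal H_{\rho(u)\iota\rho(u)^{-1}}. \tag{6}$$

**Lemma 4.** *For small $\varepsilon$, the map $\Phi$ is transverse to the hyperelliptic locus, and meets it exactly over $Z$.*

*Proof.* Let $y_*\in\overline{X_0}$ and $C_*=C(y_*,s,0)$. We use standard facts from [ACG, Ch. XI]. With $(y,s,t)$ all varying near $(y_*,s,0)$, the plumbing family is a Kuranishi family for $C_*$ and for each nearby fibre. After shrinking the base, $\operatorname{Aut}C_*$ acts on the family, and every isomorphism between fibres is induced by this action.

Suppose that a nearby smooth fibre is hyperelliptic, and let $\alpha\in\operatorname{Aut}C_*$ induce its involution. The specialization map from $H_1$ of that fibre to $H_1(C_*)$ is surjective and $\alpha$-equivariant. So $\alpha$ acts by $-1$ on $H_1(C_*)$.

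It follows that $\alpha$ acts by $-1$ on $E_s$, fixes $\infty$, and reverses every loop of the dual graph. Thus it exchanges $p_j$ and $q_j$ for every $j$. Since $p_1=1$ and $q_1=-1$, it acts on $\mathbb P^1$ by $\zeta\mapsto-\zeta$. Therefore $y_*\in Z$. By (5), $\alpha$ acts on the base by $(y,s,t)\mapsto(\sigma y,s,t)$.

Consequently, in these local coordinates, the hyperelliptic locus among smooth fibres is exactly $\{y\in Z\}$. A slice with $(s,t)$ constant is transverse to it. By compactness of $\overline{X_0}$, one $\varepsilon$ works everywhere. ∎

**Lemma 5.** *If $u\in\pi$ and $\rho(u)\in\mathcal K_g$, then $\chi(u)=0$.*

*Proof.* Base $\pi_1\Sigma_g$ in the chosen disk in $E_s$. For $a\in\{p_j,q_j\}$, let $m_a$ be a standard based loop around the hole at $a$ in the planar part of the surface. Then $[m_{p_j}]=c_j=-[m_{q_j}]$, where $c_1,\dots,c_h\in H$ are linearly independent.

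The pure braid $u$ sends $m_a$ to $l_am_al_a^{-1}$, where $l_a$ is the longitude of the strand $a$. Up to a global sign,
$$[l_a]\equiv\sum_{k\ne j}\big(\operatorname{lk}(a,p_k)-\operatorname{lk}(a,q_k)\big)c_k\pmod{c_j}.$$

By (J1), $u$ acts on $\pi_1\Sigma_g/\gamma_3$ as conjugation by an element with some homology class $v$. Recall that $\gamma_2/\gamma_3=\wedge^2H/\langle\omega\rangle$, where $\omega$ is the symplectic element. No nonzero decomposable element of $\wedge^2H$ is a multiple of $\omega$.

The braid fixes the based loops in the elliptic part. So $v\wedge x=0$ for all $x\in H_1(E_s)$, and hence $v=0$. It follows that $[l_a]\wedge c_j=0$. This means that
$$\operatorname{lk}(a,p_k)=\operatorname{lk}(a,q_k)\qquad\text{for } a\in\{p_j,q_j\},\ k\ne j.$$
Using this also with $j$ and $k$ exchanged, we see that the four linking numbers between two distinct pairs are equal. By (2), $\chi(u)=0$. ∎

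**Lemma 6.** *For every $c$, the image of $\pi$ in $\mathcal M_{g,1}/\gamma_c\mathcal I_{g,1}$ is nilpotent.*

*Proof.* Let $V=\langle c_1,\dots,c_h\rangle\subset H$. The group $\pi$ acts trivially on $V^\perp=V\oplus H_1(E_s;\mathbb Z)$ and on $H/V^\perp\cong V^*$. So it acts nilpotently on $H$, with abelian image in $Sp(2g,\mathbb Z)$.

By (J3), it acts nilpotently on $H_1(\mathcal I_{g,1};\mathbb Z)$. It therefore acts nilpotently on each $\gamma_i\mathcal I_{g,1}/\gamma_{i+1}\mathcal I_{g,1}$, since this is a quotient of a tensor power of $H_1(\mathcal I_{g,1};\mathbb Z)$. Together these filtrations give a finite central series of the image. ∎

*Proof of Proposition 1.* Let $\pi'=\tilde\rho^{-1}(\gamma_c\mathcal I_{g,1})$. Since $c\geq2$, we have $\rho(\pi')\subset\mathcal K_g$. By Lemmas 5 and 6, Lemma 3 applies to $\pi'$. It gives a class $z'\in H_d(X')$ with $J'(z')\ne0$.

Represent $z'$ by a rational cycle that lies over $X_0$ and is transverse to the preimage of $Z$. Let $z\in H_d(\mathcal K_g)$ be its image under $\Phi$. By construction, $z$ comes from $H_d(\gamma_c\mathcal I_{g,1})$.

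By Lemma 4, $J(z)$ and $J'(z')$ count the same intersection points with the same weights. A point on $u\widetilde Z$ has label $\chi(u)$ in $J'(z')$. By (6), its label in $J(z)$ is
$$e\big(\rho(u)\iota\rho(u)^{-1}\big)=\tfrac12\tau(\rho(\hat u)),\qquad\text{where}\quad\hat u=u\,\sigma_*(u)^{-1}.$$

Suppose that $u$ and $v$ give the same label in $J(z)$. Then $\rho(\hat u\hat v^{-1})\in\mathcal K_g$, so Lemma 5 gives
$$0=\chi(\hat u\hat v^{-1})=2\chi(u)-2\chi(v).$$
Thus the label of a point in $J'(z')$ is a function of its label in $J(z)$. Since $J'(z')\ne0$, we conclude that $J(z)\ne0$. ∎

## 5. Proofs of Theorem A, Corollary B and Theorem C

*Proof of Theorem A.* We may assume $c\ge2$. The image $\bar N$ of $N$ in $\mathcal I_g$ contains $\gamma_c\mathcal I_g$ and has infinite index. An infinite-index subgroup of a finitely generated nilpotent group has infinite-index image in the abelianization. So by (J2) there is a nonzero homomorphism $a:\frac12\Lambda\to\mathbb Z$ that vanishes on $\tau(\bar N)$. Consider the composite
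$$\Psi:H_d(N)\to H_d(\bar N)\xrightarrow{J_{\bar N}}\mathbb Q[\tfrac12\Lambda/\tau(\bar N)]\xrightarrow{\ a\ }\mathbb Q[t^{\pm1}].$$
We show that its image is infinite dimensional.

Let $W$ be the image of $H_d(\gamma_c\mathcal I_{g,r}^n)$ in $H_d(\mathcal K_g)$. It is $\mathcal M_g$-invariant, because $\gamma_c\mathcal I_{g,r}^n$ is normal in $\mathcal M_{g,r}^n$. By naturality, the image of $\Psi$ contains $a(J(W))$.

Placing all decorations inside one disk gives a homomorphism $\mathcal I_{g,1}\to\mathcal I_{g,r}^n$ over $\mathcal I_g$. So $W$ contains the class $z$ of Proposition 1.

We next move $z$ into general position, by a Zariski density argument of the kind used in [DP, CEP]. The representation $\Lambda\otimes\mathbb C$ of $Sp(2g,\mathbb C)$ is irreducible. Hence, for distinct $v,v'$ in the finite support of $J(z)$, the regular function $M\mapsto a(M(v-v'))$ is not identically zero. The variety $Sp(2g,\mathbb C)$ is irreducible, and $Sp(2g,\mathbb Z)$ is Zariski dense in it. So some $\varphi\in\mathcal M_g$ makes all these finitely many functions nonzero.

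By (1), $a$ is then injective on the support of $J(\varphi_*z)$. Therefore $F=a(J(\varphi_*z))$ is a nonzero Laurent polynomial.

Choose $\psi\in\mathcal I_g$ with $b=a(\tau(\psi))\ne0$. For $m\in\mathbb Z$, the class $\psi^m_*\varphi_*z\in W$ has image $t^{mb}F$. These polynomials are linearly independent. ∎

*Proof of Corollary B.* Theorem A gives $\dim H_2(\mathcal K_3)=\infty$, so $\mathcal K_3$ is not finitely presented. The remaining degrees are covered by [G3] for $k=1$, by [G2] for $k=3$, and by [BBM] for $k>3$. ∎

*Proof of Theorem C.* Take $z$ as in Proposition 1, scaled to be integral. By (1), $J$ is $\mathbb Q[\Lambda]$-linear. Its target $\mathbb Q[\frac12\Lambda]$ is a torsion-free $\mathbb Q[\Lambda]$-module. So $z$ generates a free $\mathbb Z[\Lambda]$-module, which proves part 1.

For part 2, choose a coset of $\Lambda$ in $\frac12\Lambda$ on which $J(z)$ is nonzero. Regard that part of $J(z)$ as a nonzero Laurent polynomial $F$ in $R=\operatorname{rank}\Lambda$ variables.

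Project the image of $J_{N_\ell}\otimes\mathbb C$ to this coset. The projection contains the ideal generated by $F$ in $\mathbb C[\Lambda/\ell\Lambda]$. The dimension of this ideal is the number of $R$-tuples of $\ell$-th roots of unity at which $F\ne0$. By the Schwartz–Zippel bound, this number is at least $\ell^R-C_g\ell^{R-1}$, where $C_g$ depends only on $F$. Finally, $\ell^R=[\mathcal I_g:N_\ell]$. ∎

## 6. Proof of Theorem D

Put $m=3g-5=\operatorname{cd}\mathcal I_g$ and $G=\mathcal I_{g,r}^n$. Call a class in $H_k(\mathcal I_g)$ *subsurface-supported* if it comes from the Torelli group $\mathcal I(S)$ of a subsurface $S$ of genus $g-1$ with one boundary component. We use the following known fact.

> For $2g-3\le k\le m$, there are infinitely many linearly independent subsurface-supported classes in $H_k(\mathcal I_g)$.

For $g=2$ these are classes of separating twists [Me]. For $g\ge3$ they are the classes of [BBM] and [G1], as described in [G1, §2].

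**Degrees $2g-3\le k\le m$.** Isotope $S$ so that its complement contains all the decorations. Then $\mathcal I(S)\to\mathcal I_g$ lifts to $G$. So $H_k(G)\to H_k(\mathcal I_g)$ has infinite-dimensional image.

**Degrees $m+j$ with $1\le j\le n+2r$.** By the Birman exact sequence, the kernel of $G\to\mathcal I_g$ is $\pi_1Y$. Here $Y$ is the aspherical space of configurations of $n+r$ distinct ordered points of $\Sigma_g$, with tangent directions at the last $r$ points.

Let $U\Sigma_g$ be the unit tangent bundle, and let $Y'=\Sigma_g^{\,n}\times(U\Sigma_g)^r$, which contains $Y$. The Gysin sequence shows that $\mathcal I_g$ acts trivially on $H_*(Y')$. The Hochschild–Serre spectral sequence of $G\to\mathcal I_g$ has no columns beyond column $m$. It therefore gives a map
$$H_{m+j}(G)\twoheadrightarrow E^\infty_{m,j}\subset H_m(\mathcal I_g;H_j(Y))\to H_m(\mathcal I_g)\otimes H_j(Y'). \tag{7}$$

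Let $z\in H_m(\mathcal I(S))$. Place the decorations on disjoint parallel nonseparating curves in the one-holed torus complementary to $S$. The pushes along these curves and the twists about the disks commute with each other and with $\mathcal I(S)$.

For each point, select either nothing or its push. For each disk, select nothing, its push, or both its push and its twist. We can select exactly $j$ elements in this way, and they define a torus $T^j$.

The class of $T^j$ in $H_j(Y')$ is nonzero, by the Künneth formula. Indeed, a nonseparating curve is nonzero in $H_1(\Sigma_g)$, and by the Gysin sequence its preimage torus is nonzero in $H_2(U\Sigma_g)$.

By naturality, (7) sends $z\times[T^j]$ to $z\otimes[T^j]$. Infinitely many independent subsurface-supported classes $z$ therefore give infinitely many independent classes in $H_{m+j}(G)$.

**The top degree.** Consider an extension $1\to F\to G_1\to G_0\to1$ with $\operatorname{cd}F\le a$ and $\operatorname{cd}G_0\le b$. Then $\operatorname{cd}G_1\le a+b$, and
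$$H_{a+b}(G_1)=H_b(G_0;H_a(F)).$$
The functor $H_b(G_0;-)$ is left exact. So if $H_a(F)$ has a nonzero invariant vector, then $H_b(G_0)$ embeds in $H_{a+b}(G_1)$.

We build $G$ from $\mathcal I_g$ by extensions of three kinds.

1. Adding the first point has $F=\pi_1\Sigma_g$ and $a=2$. The fundamental class is invariant.
2. Adding each of the other $n+r-1$ points has $F$ free and $a=1$. For the second point, all of $H_1(F)=H\otimes\mathbb Q$ is invariant. For later points, a loop around a puncture gives a nonzero invariant class.
3. Replacing each of $r$ points by a disk is a central extension by $\mathbb Z$, with $a=1$.

Hence $\operatorname{cd}G\le m+n+2r+1=3g-4+n+2r$. Moreover, the infinite-dimensional space $H_m(\mathcal I_g)$ embeds in $H_{3g-4+n+2r}(G)$.

**Low degrees for $g\le3$.** For $g=2$, only $k=0$ remains. For $g=3$, it suffices to show that $H_p(\mathcal I_3;H_q(Y))$ is finite dimensional when $p+q\le2$. For $p\le1$ this holds because $\mathcal I_3$ is finitely generated. For $(p,q)=(2,0)$ it is the theorem of [G5]. ∎
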